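\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\SAF}{SAF}
\DeclareMathOperator{\SL}{SL}

\title[The $\alpha$-Ricci Flow on Surfaces of Higher Genus]{Long-Time Behavior of the $\alpha$-Ricci Flow on Surfaces of Higher Genus}
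\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the cohomology classes in which the $\alpha$-Ricci flow converges on a closed surface of genus at least two, the case left open by Guo and Wang. Every solution is immortal and of Type III, and $g(t)/2t$ approaches a compact connected set of hyperbolic surfaces, possibly with cusps. All solutions in a nonzero class $[\alpha]$ converge if and only if $[\alpha]$ is rational. Some solution converges if and only if the Sah--Arnoux--Fathi invariant of $[\alpha]$ vanishes. In particular, for almost every class, no initial data give a convergent flow. For certain symmetric data we compute the set of limits. It is the limit set of a geodesic ray on a Teichm\"uller curve, and is governed by the continued fraction of a ratio of periods. The same mechanism produces Type III generalized Ricci flows on closed four-manifolds with diameter $O(\sqrt t)$ and a continuum of Gromov--Hausdorff blow-down limits.
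\end{abstract}
\maketitle

\section{Introduction}

\subsection{The $\alpha$-Ricci flow on surfaces}
A family of metrics $g(t)$ and closed 1-forms $\alpha(t)$ is an \emph{$\alpha$-Ricci flow} if
\begin{equation}\label{flow}
\frac{\partial g}{\partial t}=-2\ric+\frac12\alpha\otimes\alpha,\qquad
\frac{\partial\alpha}{\partial t}=-dd_g^*\alpha .
\end{equation}
The de Rham class $[\alpha]$ does not change with time. Exact forms give List's flow \cite{List}, and forms with a cyclic group of periods give M\"uller's Ricci--harmonic map flow \cite{Mul} with a circle as target.

Guo and Wang \cite{GW} studied \eqref{flow} on the 2-torus and found that the outcome depends on the arithmetic of $[\alpha]$. The metrics $g(t)/t$ collapse to a circle when the class is rational and, along a sequence of times, to a point when it is irrational. They left higher genus open. There, Lott and Sesum \cite{LS} had shown for exact forms that the thick part becomes asymptotically hyperbolic. Buzano and Rupflin \cite{BR} proved long-time existence for a class of Ricci--harmonic map flows that includes the rational case, and noted that the domain can degenerate at infinite time. Neither paper decides whether a limit exists.

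In higher genus we show that arithmetic controls the existence of the limit itself, and that there are three kinds of classes.

\subsection{Estimates for geometric quantities}
Throughout, $M$ is a closed connected oriented surface of genus $p\ge2$, $A_0=4\pi(p-1)$, and $[\alpha]\ne0$. We write $h(t)$ for the metric of curvature $-1$ conformal to $g(t)$.

\begin{theorem}\label{t:estimates}
For any initial data on $M$, there is a constant $C$ such that the solution of \eqref{flow} has the following properties.
\begin{itemize}
\item It exists on $[0,\infty)$, and $|R|+|\alpha|^2\le C/(1+t)$.
\item For $t\ge2$,
\[
\int_M|\alpha|^2\,dA+\Big|\frac{\area(g(t))}{2t}-A_0\Big|\le\frac C{\log t}.
\]
\item For every $\eps>0$ and $k$, the tensors $g(t)/2t-h(t)$ and $\alpha(t)$ tend to zero in the $C^k(h(t))$ norm on the $\eps$-thick part of $h(t)$.
\end{itemize}
\end{theorem}

The first item extends estimates of \cite{LS}, as anticipated in \cite[Section 4]{GW}.

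Let $\M$ be the moduli space of $M$ and $\Mb$ its Deligne--Mumford compactification, with the Weil--Petersson distance $d_{WP}$. A point of $\Mb$ is a complete oriented hyperbolic surface of area $A_0$, possibly disconnected, together with a pairing of its cusps.

\begin{definition}
The \emph{limit set} $\Omega\subset\Mb$ of a solution is the set of accumulation points of $(M,h(t))$ as $t\to\infty$. The solution \emph{converges} if $\Omega$ is one point.
\end{definition}

By Theorem~\ref{t:estimates}, $\Omega$ consists of the subsequential limits of $(M,g(t)/2t)$, in the sense of smooth convergence modulo diffeomorphisms away from the pinching curves. It is nonempty, compact and connected. Only finitely many points of $\Mb$ share an isometry type. Hence a solution that does not converge has a continuum of pairwise non-isometric limits.

\subsection{Long-time behavior in higher genus}
A \emph{multicurve} is a finite union of disjoint, pairwise non-isotopic, essential simple closed curves.

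\begin{definition}\label{d:classes}
A nonzero class $a\in H^1(M,\R)$ is \emph{rational} if its periods form a cyclic group. A multicurve $\Gamma$ \emph{carries} $a$ if $a$ vanishes on every loop in $M\setminus\Gamma$. The class is \emph{isotropic} if some multicurve carries it.
\end{definition}

Isotropy can be read off from the periods. If $\mu_j,\nu_j$ is a symplectic basis of $H_1(M,\Z)$, then $a$ is isotropic exactly when the Sah--Arnoux--Fathi invariant \cite{Arn}
\[
\SAF(a)=\sum_{j=1}^p a(\mu_j)\wedge a(\nu_j)\in\R\wedge_\Q\R
\]
vanishes (Lemma~\ref{l:isotropic}). Rational classes are isotropic. Our main result is the following.

\begin{theorem}\label{t:main}
Fix a nonzero class $[\alpha]\in H^1(M,\R)$.
\begin{enumerate}[label=(\roman*)]
\item If $[\alpha]$ is rational, then every solution in this class converges.
\item If $[\alpha]$ is isotropic but not rational, then both convergent and non-convergent solutions exist in this class. The initial data of the convergent ones form a $C^\infty$-open subset of the data in this class.
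\item If $[\alpha]$ is not isotropic, then no solution in this class converges.
\end{enumerate}
Moreover, there is $\delta=\delta(p)>0$ such that $\diam_{WP}\Omega\ge\delta$ for every non-convergent solution. The limit $Y$ of a convergent solution is obtained by pinching a multicurve that carries $[\alpha]$, and
\begin{equation}\label{rates}
d_{WP}(h(t),Y)=O\big((\log t)^{-1/2}\big),\qquad \int_M|\alpha|^2dA=O\big((\log t)^{-2}\big).
\end{equation}
\end{theorem}

\begin{remark}
In genus two, the periods $(1,0,0,0)$, $(1,0,\sqrt2,0)$ and $(1,\sqrt2,0,0)$ on $(\mu_1,\nu_1,\mu_2,\nu_2)$ illustrate the three cases. The isotropic classes lie in a countable union of $p$-dimensional subspaces of $\R^{2p}$, so almost every class falls under (iii).
\end{remark}

In the presence of symmetry we can identify the limits. Let $F$ be a finite group of orientation-preserving diffeomorphisms of $M$ such that $M/F$ is a torus with exactly one branch point. Such a group exists for every odd $p$ (Section~\ref{s:symmetric}). Pulling back the conformal structure of $\mathbb C/(\Z+z\Z)$ gives a hyperbolic surface $X_z$ for each $z\in\HH^2$. These surfaces form a Teichm\"uller curve $\mathcal C\subset\M$. For irrational $\xi$, let $\Lambda(\xi)\subset\mathcal C$ be the set of accumulation points in $\M$ of $X_{\xi+is}$ as $s\downarrow0$.

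\begin{theorem}\label{t:fractions}
Let the initial data be $F$-invariant. Suppose that the induced class on $M/F$ has periods $a_1,a_2$ on the generators $1,z$, with $\xi=a_2/a_1$ irrational. Then $\Omega\cap\M=\Lambda(\xi)$. Furthermore:
\begin{enumerate}[label=(\roman*)]
\item $\diam(M,g(t))=O(\sqrt t)$ if and only if the continued fraction of $\xi$ has bounded partial quotients. In this case the conformal parameter satisfies
\[d_{\HH^2}(z(0),z(t))=\log\log t+O(1).\]
\item If $\xi$ is a quadratic irrational, then $\Omega$ is a closed geodesic of $\mathcal C$.
\item For almost every $\xi$, the set $\Omega$ contains all of $\mathcal C$.
\end{enumerate}
\end{theorem}

The same phenomenon occurs for the generalized Ricci flow \cite{GFS} of a metric $\bar g$ and a closed 3-form $H$,
\begin{equation}\label{grf}
\partial_t\bar g=-2\ric+\tfrac12H^2,\qquad\partial_tH=-dd^*H,\qquad H^2_{ij}=H_{ikl}H_j{}^{kl}.
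\end{equation}

\begin{theorem}\label{t:grf}
Let $M$ and $F$ be as above, and let $\xi$ be irrational with bounded partial quotients. There is an immortal solution of \eqref{grf} on the closed four-manifold $M\times\mathbb T^2$ with
\[
|\mathrm{Rm}|+|H|^2=O(t^{-1}),\qquad\diam=O(\sqrt t),
\]
such that the Gromov--Hausdorff limits of $\bar g(t)/2t$ as $t\to\infty$ are exactly the surfaces in $\Lambda(\xi)$. In particular, there is a continuum of them.
\end{theorem}

\begin{remark}
These curvature and diameter bounds are the setting of the subsequential blow-down theory of Lott \cite{Lott}; see Gindi and Streets \cite{GiS} for \eqref{grf}. For the related Teichm\"uller harmonic map flow, Kohout, Rupflin and Topping \cite{KRT} obtained non-unique limits with a specially constructed smooth target, and excluded that behavior for analytic closed targets. Our equations are analytic, and the non-uniqueness comes from the cohomology class.
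\end{remark}

\begin{remark}
We do not compute $\Omega$ for general data in Theorem~\ref{t:main}(iii), and we do not describe the limiting geometry inside the pinching collars.
\end{remark}

\subsection{Sketch of the proof}
The trace-free part of $\alpha\otimes\alpha$ vanishes only where $\alpha$ does. This forces the energy $\int|\alpha|^2$ to tend to zero. A curve whose hyperbolic length stays bounded must then have period zero, and so the class of a convergent solution is carried by the pinched curves. This gives Theorem~\ref{t:main}(iii). An equivariant version, with a mod $2$ cup product on a non-orientable quotient as the obstruction, gives the non-convergent solutions in (ii).

Convergence comes from a \L ojasiewicz inequality, used as in \cite{Sim}. Since the limit is always degenerate, the usual analytic arguments for such an inequality are not available. We prove one directly, with constants that are uniform under pinching (Theorem~\ref{t:loj}). Arithmetic enters there through the principle that sufficiently small periods vanish.

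For Theorems~\ref{t:fractions} and \ref{t:grf} we show that, over compact subsets of $\M$, the conformal structure approximately follows the Weil--Petersson gradient flow of the Hodge energy of $[\alpha]$. On $\mathcal C$ the gradient lines are hyperbolic geodesics.

\subsection{Organization of the paper}
Section~\ref{s:prelim} collects facts on cohomology classes and hyperbolic surfaces. Theorem~\ref{t:estimates} is proved in Section~\ref{s:estimates}. Section~\ref{s:necessary} relates convergence to isotropy, and Section~\ref{s:loj} contains the \L ojasiewicz inequality. Sections~\ref{s:main}, \ref{s:fractions} and \ref{s:grf} prove Theorems~\ref{t:main}, \ref{t:fractions} and \ref{t:grf}.

\section{Preliminaries}\label{s:prelim}

\subsection{Isotropic classes}
By Poincar\'e duality, $\Gamma=\bigcup\gamma_i$ carries $a$ if and only if
\begin{equation}\label{carried}
a(\sigma)=\sum_i\lambda_i\,(\gamma_i\cdot\sigma)\qquad\text{for all }\sigma\in H_1(M,\Z),
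\end{equation}
for some real numbers $\lambda_i$ and some choice of orientations. Choose a $\Q$-basis $t_1,\dots,t_r$ of the span of the periods of $a$, and write $a=\sum t_ix_i$ with $x_i\in H^1(M,\Q)$. Let $W(a)$ be the $\Q$-span of the $x_i$. It has dimension $r$, and $r=1$ exactly when $a$ is rational. For an integral cycle $\sigma$, we have $a(\sigma)=0$ if and only if all $x_i(\sigma)=0$. Thus a multicurve carries $a$ if and only if it carries all of $W(a)$.

We use that the mapping class group surjects onto $\mathrm{Sp}(2p,\Z)$, which acts transitively on the rational isotropic subspaces of each dimension.

\begin{lemma}\label{l:isotropic}
The following are equivalent: $a$ is isotropic; the cup product vanishes on $W(a)$; $\SAF(a)=0$.
\end{lemma}
\begin{proof}
We have $\SAF(a)=\sum_{i<k}\langle x_i\cup x_k,[M]\rangle\,t_i\wedge t_k$, so the last two conditions agree. Classes carried by one multicurve have zero cup products by \eqref{carried}. Conversely, a rational isotropic subspace can be moved by a diffeomorphism into the span of the duals of $p$ disjoint curves.
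\end{proof}

\begin{lemma}\label{l:involution}
Let $a$ be isotropic and not rational. There is a free orientation-reversing involution $\iota$ of $M$ with $\iota^*a=a$ such that no $\iota$-invariant multicurve carries $a$.
\end{lemma}
\begin{proof}
Let $N$ be the connected sum of $\mathbb T^2$ with $p-1$ projective planes. Its orientation cover has genus $p$; write it as $\pi:M\to N$, with deck transformation $\iota$. Let $x,y\in H^1(N,\Z)$ be the pullbacks of a basis of $H^1(\mathbb T^2,\Z)$ under the collapsing map $N\to\mathbb T^2$. Then $x\cup y\ne0$ modulo $2$.

The space $\pi^*H^1(N,\Q)$ has dimension $p$, and is isotropic because $H^2(N,\Q)=0$. Since $2\le\dim W(a)\le p$, we may compose $\pi$ with a diffeomorphism of $M$ to arrange
\[
\pi^*x,\ \pi^*y\in W(a)\subset\pi^*H^1(N,\Q).
\]
Then $\iota^*a=a$.

Suppose an invariant multicurve $\Gamma$ carries $a$, and hence $\pi^*x$ and $\pi^*y$. Its image $\pi(\Gamma)$ is an embedded 1-manifold. The integral classes $x,y$ vanish on every loop in $N\setminus\pi(\Gamma)$, since the square of the loop lifts. They also vanish on each component of $\pi(\Gamma)$, since twice that component can be pushed off $\pi(\Gamma)$. By the first fact, $x$ is dual modulo $2$ to a sum $c$ of components of $\pi(\Gamma)$. By the second, $\langle x\cup y,[N]\rangle=y(c)=0$ modulo $2$. This is a contradiction.
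\end{proof}

\subsection{Moduli space and collars}\label{s:collars}
Recall that $Y_i\in\M$ converges to $Y\in\Mb$ if there are geodesic multicurves $\Gamma_i\subset Y_i$ with lengths tending to zero, and diffeomorphisms $Y\to Y_i\setminus\Gamma_i$ respecting orientations and the pairing of cusps, under which the metrics converge smoothly on compact sets.

We identify the tangent space of Teichm\"uller space $\mathcal T$ at $h$ with the trace-free, divergence-free symmetric tensors, and normalize the Weil--Petersson norm to be the $L^2(h)$ norm. Let $\Pi$ be the orthogonal projection onto this space, and let $k^\circ$ denote the trace-free part of a tensor $k$. A path of metrics $g=e^{2w}h$ defines a path $X$ in $\mathcal T$ with velocity
\begin{equation}\label{velocity}
X'=\Pi\big(e^{-2w}(g')^\circ\big);
\end{equation}
see \cite[Section 2]{BR}. The compact space $\Mb$ is the Weil--Petersson completion of $\M$ \cite{Mas}. The length $\ell_\gamma$ of a simple closed geodesic satisfies \cite{Wol}
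\begin{equation}\label{wolpert}
|\nabla\sqrt{\ell_\gamma}|\le C\qquad\text{where }\ell_\gamma\le1.
\end{equation}

By the collar lemma \cite[Chapter 4]{Bus}, there are at most $3p-3$ simple closed geodesics of length $\ell<1$, and they have disjoint collars
\[
h=\rho^2(ds^2+d\theta^2),\qquad \rho=\frac{\ell}{\cos(\ell s)}\le2,\qquad\theta\in\R/\Z .
\]
Sets defined by conditions on $\rho$ are understood as subsets of these collars. For $0<\eta\le1$, direct computation in each collar gives
\begin{equation}\label{collar}
\area_h\{\rho<\eta\}\le2\eta,\qquad|d\rho|_h\le\rho,
\end{equation}
and shows that each component of $\{\eta\le\rho\le1\}$ has $s$-length at most $\pi/\eta$. Put $M_\eta=M\setminus\{\rho<\eta\}$. We call the components of $M_1$ \emph{cores}. By compactness of $\Mb$, each core is $C(p)$-bi-Lipschitz diffeomorphic to one of finitely many compact Riemannian surfaces, possibly with boundary.

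\section{Geometric quantity estimates}\label{s:estimates}

\subsection{The normalized flow}
Short-time existence, uniqueness and continuous dependence on the data follow from DeTurck's trick, as in \cite{List,Mul}. Choose $t_0>0$ such that
\begin{equation}\label{t0}
R-\tfrac14|\alpha|^2\ge-1/t_0,\qquad|\alpha|^2\le2/t_0\qquad\text{at }t=0.
\end{equation}
Put $\tau=\frac12\log(1+t/t_0)$, $\beta=\alpha/2$ and $a=[\beta]$. \emph{From now on $g$ denotes the normalized metric $g(t)/(2(t+t_0))$}, unless stated otherwise, and $K$ is its Gauss curvature. With $S=2K+2-|\beta|^2$, the flow becomes
\begin{equation}\label{normalized}
\partial_\tau g=-Sg+2(\beta\otimes\beta)^\circ,\qquad\partial_\tau\beta=-dd^*\beta .
\end{equation}
Since $|(\beta\otimes\beta)^\circ|^2=\frac12|\beta|^4$, the evolution equations of \cite[Theorems 4.1 and 4.2]{GW} take the form
\begin{align*}
(\partial_\tau-\Delta)|\beta|^2&=-2|\nabla\beta|^2+2|\beta|^2(1-|\beta|^2),\\
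(\partial_\tau-\Delta)S&=S(S-2)+|\beta|^4+2(d^*\beta)^2 .
\end{align*}
By \eqref{t0} and the maximum principle,
\[
|\beta|\le1,\qquad S\ge0,\qquad\text{and hence}\quad K\ge-1.
\]
Let $A$ be the area of $g$, and define
\[
E=\int|\beta|^2dA,\qquad Z=\int S\,dA,\qquad D=\int\big(|\beta|^4+2(d^*\beta)^2\big)dA,\qquad G=2E+Z.
\]
The Gauss--Bonnet theorem gives
\begin{equation}\label{GB}
\int(K+1)\,dA=A-A_0=\tfrac12(E+Z).
\end{equation}
From \eqref{normalized} we get $A'=-Z$. Since $E$ is conformally invariant, only the trace-free part of $\partial_\tau g$ contributes to $E'$. Together with \eqref{GB}, this gives
\begin{equation}\label{monotone}
E'=-D,\qquad Z'=D-2Z,\qquad G'=-(D+2Z).
\end{equation}

\begin{lemma}\label{l:decay}
As long as the solution exists, $E\le A(0)/\tau$ and $G\le C/\tau$.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, $E^2\le AD\le-A(0)E'$, which gives the first bound. For the second,
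\[
Z(\tau)=e^{-2\tau}Z(0)+\int_0^\tau e^{-2(\tau-s)}D(s)\,ds\le e^{-\tau}\big(Z(0)+E(0)\big)+E(\tau/2).\qedhere
\]
\end{proof}

\subsection{The Type III estimate}
On the universal cover write $\beta=du$, with $u$ solving the heat equation. In the unnormalized variables, $g+e^{2u}dz^2$ is a complete Ricci flow on $\tilde M\times\R$ after pulling back by the flow of $\nabla u$; see \cite{LS,GW}. Its curvature components are $K$ and $-(\nabla\beta+\beta\otimes\beta)$. The slices $z=\mathrm{const}$ are totally geodesic. Shi's estimates \cite{Shi} therefore give, in the normalized variables, the following statement. If $Q\ge1$ and $S+|\nabla\beta|\le Q$ on $M\times[\tau-Q^{-1},\tau]$, then
\begin{equation}\label{shi}
|\nabla^kK|+|\nabla^{k+1}\beta|\le C_kQ^{1+k/2}\qquad\text{at time }\tau .
\end{equation}

\begin{lemma}\label{l:loop}
Let $g$ be a metric on $M$ with $-1\le K\le Q$ and $A-A_0<\pi$. If $\inj(x)<\pi/\sqrt Q$, there is an essential simple geodesic loop at $x$ of length $2\inj(x)$.
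\end{lemma}
\begin{proof}
Klingenberg's lemma gives a simple geodesic loop of this length. If it were null-homotopic, it would bound a disc of total curvature at least $\pi$. But $\int K^+dA\le A-A_0$ by the first equality in \eqref{GB}.
\end{proof}

\begin{proposition}\label{p:typeIII}
The solution exists for all time, and $K$, $\beta$ and all their covariant derivatives are bounded uniformly in $\tau$.
\end{proposition}
\begin{proof}
We use blow-up arguments in the spirit of \cite{LS} and \cite[Theorem 4.4]{GW}. By \eqref{shi}, it suffices to bound $S+|\nabla\beta|$.

\textbf{Step 1}: Finite times. The three-dimensional metric has a cocompact isometry group, containing the translations in $z$ and the maps $(x,z)\mapsto(\gamma x,e^{-a(\gamma)}z)$ for $\gamma\in\pi_1(M)$. So Perelman's noncollapsing theorem applies on finite time intervals \cite[Theorem 26.2]{KL}. Suppose the curvature blows up in finite time, and rescale at points where it is maximal up to that time. The rescaled norm of $\beta$ tends to zero, as does the rescaled lower bound for $K$. The limit is thus the product of $\R$ with a noncompact two-dimensional $\kappa$-solution. No such solution exists \cite[11.3]{Per}.

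\textbf{Step 2}: Infinite time. Suppose that
\[
Q_i=(S+|\nabla\beta|)(x_i,\tau_i)=\max_{M\times[0,\tau_i]}(S+|\nabla\beta|)\to\infty,\qquad\tau_i\to\infty .
\]
Interpolating along geodesics between $|\beta|\le1$ and $|\nabla^2\beta|\le CQ_i^{3/2}$ gives $|\nabla\beta|\le CQ_i^{3/4}$. Hence $K(x_i,\tau_i)\ge Q_i/4$ for large $i$. By \eqref{shi}, the curvature $K_i$ of $Q_ig(\tau_i)$ satisfies $-Q_i^{-1}\le K_i\le1$ everywhere, and $K_i\ge1/8$ on $B(x_i,r)$ for a fixed $r>0$.

Since $\int K^+dA\le A-A_0\to0$, the area of this ball tends to zero, and so does $\inj(x_i)$. Lemma~\ref{l:loop} gives essential simple loops at $x_i$ with rescaled lengths tending to zero. The cover corresponding to such a loop is a complete cylinder whose ends are separated by the lifted loop. It contains a geodesic line joining the two ends. Parametrize the line by arclength $s$ so that it meets the loop at $s=0$. The second variation formula with $\varphi=\exp(-|s|/\sqrt{Q_i})$ gives
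\[
\int_\R(K_i+Q_i^{-1})\varphi^2ds\le\int_\R\big(\varphi'^2+Q_i^{-1}\varphi^2\big)ds=2Q_i^{-1/2}.
\]
The integrand on the left is nonnegative, and for large $i$ it is at least $1/16$ on $|s|\le r/2$. This is a contradiction.
\end{proof}

\subsection{The conformal factor}
\begin{lemma}\label{l:conformal}
Let $g=e^{2w}h$ be a metric on $M$ with $K\ge-1$. Then $w\ge0$. Suppose also that $|\nabla^kK|\le C_k$ for all $k\ge0$, and fix $\eps>0$. As $A-A_0\to0$, the injectivity radius of $g$ stays bounded below on the $\eps$-thick part of $h$, and $w\to0$ there in every $C^k$ norm.
\end{lemma}
\begin{proof}
We have $\Delta_gw=-K-e^{-2w}$. At a minimum of $w$ this gives $e^{-2w}\le1$, so $w\ge0$. Loops are thus at least as long for $g$ as for $h$, and Lemma~\ref{l:loop} gives the injectivity radius bound.

Since $w\ge0$ and $|\Delta_gw|\le C$, the Harnack inequality and the gradient estimate, applied in exponential coordinates, give $|\nabla w|\le C(1+w)$. So $1-e^{-2w}$ is nonnegative and uniformly Lipschitz, and its $g$-integral is $A-A_0$. It therefore tends to zero uniformly on each thick part. Elliptic regularity then bounds all derivatives of $w$ there, and interpolation finishes the proof.
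\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:estimates}]
The first item is Proposition~\ref{p:typeIII}. The second follows from Lemma~\ref{l:decay} and \eqref{GB}. For the third, use Lemma~\ref{l:conformal} for the metric, and interpolate between $E\to0$ and the derivative bounds for $\beta$.
\end{proof}

By \eqref{velocity} and $h\le g$, the path $X(\tau)\in\mathcal T$ of conformal classes satisfies
\begin{equation}\label{speed}
X'=2\Pi\big(e^{-2w}(\beta\otimes\beta)^\circ\big),\qquad|X'|^2\le2\int|\beta|_g^4\,dA_h\le2D.
\end{equation}

\section{The limit set and isotropy of $[\alpha]$}\label{s:necessary}

\begin{proposition}\label{p:necessary}
There is $\delta=\delta(p)>0$ with the following property. If $\diam_{WP}\Omega<\delta$, then there is $\eps\in(0,\frac14)$ such that, for all large $\tau$, the simple closed geodesics of $h(\tau)$ shorter than $\eps$ form a multicurve $\Gamma$ of fixed isotopy class, and $\Gamma$ carries $a$. If $\Omega=\{Y\}$, we may take $\Gamma$ to be the multicurve pinched in $Y$.
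\end{proposition}
\begin{proof}
Given $Y\in\Mb$, choose $\eps<\frac14$ smaller than the length of every closed geodesic of $Y$. Choose $L>1$ outside the length spectrum of $Y$ such that the simple closed geodesics shorter than $L$, together with the loops around the cusps, span $H_1(Y,\R)$. Then $Y$ has a neighborhood $U_Y$ in which every closed surface $Y'$ has these properties:
\begin{enumerate}[label=(\alph*)]
\item no simple closed geodesic has length $\eps$ or $L$;
\item those shorter than $\eps$ form the multicurve $\Gamma'$ that is pinched in $Y$;
\item the span in $H_1(Y',\R)$ of those shorter than $L$ contains the image of $H_1(Y'\setminus\Gamma',\R)$.
\end{enumerate}
This follows from the description of convergence in Section~\ref{s:collars}. Indeed, a simple closed geodesic of bounded length either belongs to $\Gamma'$ or avoids its collars once $Y'$ is close to $Y$.

Let $2\delta$ be a Lebesgue number of the cover $\{U_Y\}$. If $\diam\Omega<\delta$, then $h(\tau)$ lies in a single $U_Y$ for $\tau\ge\tau_1$. If $\Omega$ is a point, take $Y$ to be that point. By (a) and continuity of length functions, the sets of isotopy classes of simple curves shorter than $\eps$, and of those shorter than $L$, do not change for $\tau\ge\tau_1$. A curve $\sigma$ in the second set always has a collar of conformal modulus at least $m(L)>0$. Applying Cauchy--Schwarz on each circle of this collar gives
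\[
m(L)\,a(\sigma)^2\le E(\tau)\to0 .
\]
So $a(\sigma)=0$, and (c) shows that $\Gamma$ carries $a$.
\end{proof}

\section{A \L ojasiewicz inequality that is uniform under pinching}\label{s:loj}

\begin{definition}
Let $\lambda>0$ and let $h$ be a hyperbolic metric. The pair $(h,a)$ has \emph{gap} $\lambda$ if one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item every nonzero period of $a$ has absolute value at least $\lambda$;
\item \eqref{carried} holds for a geodesic multicurve whose components are shorter than $1$, and every nonzero sum $\sum\epsilon_i\lambda_i$ with $\epsilon_i\in\{0,\pm1\}$ has absolute value at least $\lambda$.
\end{enumerate}
\end{definition}

In this section the constants $C$ and $C_1$ depend only on $p$.

\begin{lemma}\label{l:primitive}
There is $C_1$ with the following property. Let $(h,a)$ have gap $\lambda$, let $\beta\in a$ have energy $E$, and let $0<\eta\le\frac12$. If $m:=C_1\sqrt{E/\eta}<\lambda$, then $\beta=du$ on $M_\eta$ for a function $u$ with
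\[
\area_h\{|u|\ge m\}\le C\eta .
\]
\end{lemma}
\begin{proof}
The circles $\{\rho=1\}$ cut $M_\eta$ into a bounded number of blocks. These are the cores and the \emph{tubes}, by which we mean the components of $\{\eta\le\rho\le1\}$.

First, $\beta$ is exact on each core. In case (b) this holds because cores avoid the multicurve. In case (a), the uniform geometry of the cores provides generators of their homology with periods at most $C\sqrt E$. For large $C_1$ these periods are less than $\lambda$, so they vanish. Every tube shares a circle with a core, so $\beta$ is exact on tubes too.

On a core, a primitive $u$ with mean $\bar u$ satisfies $\|u-\bar u\|^2_{L^2(h)}\le CE$. Its mean on each boundary circle is within $C\sqrt E$ of $\bar u$. These are the Poincar\'e and trace inequalities. On a tube, let $\bar u(s)$ be the mean of a primitive over the circle at height $s$. Cauchy--Schwarz, Wirtinger's inequality and $\rho\le1$ give
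\[
\operatorname{osc}\bar u\le\sqrt{\pi E/\eta},\qquad\|u-\bar u\|_{L^2(h)}^2\le E .
\]

Consider the graph whose vertices are the blocks and whose edges are the circles $\{\rho=1\}$, and choose a spanning forest. In each tree, normalize $\bar u=0$ on one core. Choose the other additive constants so that the primitives agree across the edges of the tree. By the estimates above, if $C_1$ is large, then all the means $\bar u$ and all the boundary means have absolute value at most $m/2$.

Across a remaining edge, the primitives differ by a constant of size at most $m<\lambda$. This constant is the period of a loop that passes through each tube at most once. In either case (a) or (b), it must be zero. So the primitives fit together to a function $u$ on $M_\eta$. Finally, $|u|\ge m$ implies $|u-\bar u|\ge m/2$, and this happens on a set of area at most $CE/m^2\le C\eta$.
\end{proof}

\begin{theorem}\label{t:loj}
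There is $\eps_0=\eps_0(p,\lambda)>0$ such that the following holds. If $(g,\beta)$ satisfies $S\ge0$ and $G\le\eps_0$, and $(h,[\beta])$ has gap $\lambda$, then
\[
G^{3/2}\le C\,(D+2Z).
\]
\end{theorem}
\begin{proof}
Take $\eps_0\le\frac14$. If $Z\ge E$, then $G^{3/2}\le G\le3Z$. So assume $Z<E$. Then $G\le3E$ and $A-A_0\le E$.

Put $\eta=\sqrt E$, so that $m=C_1E^{1/4}$. For small $\eps_0$ we have $m<\lambda$, and Lemma~\ref{l:primitive} provides $u$. Let
\[
U=\{\rho<2\eta\}\cup\{x\in M_\eta:|u|\ge m\},\qquad E_U=\int_U|\beta|^2dA .
\]
Since $g\ge h$, we have $\area_gU\le\area_hU+(A-A_0)\le C\sqrt E$. Hence
\begin{equation}\label{EU}
E_U\le(D\area_gU)^{1/2}\le CE^{1/4}D^{1/2}.
\end{equation}

Let $\chi$ equal $0$ on $\{\rho\le\eta\}$, $(\rho-\eta)/\eta$ on $\{\eta\le\rho\le2\eta\}$, and $1$ elsewhere. By \eqref{collar}, the conformally invariant norm $\|d\chi\|_{L^2}$ is at most $C\sqrt\eta=CE^{1/4}$. Let $v$ be the truncation of $u$ to $[-m,m]$. Then $\chi v$ extends by zero to a Lipschitz function on $M$, and $d\chi$ vanishes almost everywhere outside $U$. Integrating by parts with respect to $g$, we obtain
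\begin{align*}
E-E_U\le\int\chi\langle dv,\beta\rangle\,dA&=\int\chi v\,d^*\beta\,dA-\int v\langle d\chi,\beta\rangle\,dA\\
&\le m\sqrt{AD}+m\|d\chi\|_{L^2}\sqrt{E_U}\\
&\le CE^{1/4}D^{1/2}+C\sqrt{EE_U}.
\end{align*}
Young's inequality and \eqref{EU} now give $E\le CE^{1/4}D^{1/2}$, that is, $E^{3/2}\le CD$.
\end{proof}

\begin{corollary}\label{c:length}
Suppose $(h(\tau),a)$ has gap $\lambda$ on $[\tau_1,\tau_2]$ and $G(\tau_1)\le\eps_0$. Then
\[
\int_{\tau_1}^{\tau_2}|X'|\,d\tau\le CG(\tau_1)^{1/4},\qquad G(\tau_2)\le C(\tau_2-\tau_1)^{-2}.
\]
\end{corollary}
\begin{proof}
By \eqref{monotone} and Theorem~\ref{t:loj}, $G^{3/2}\le-CG'$. This gives the second bound. With \eqref{speed}, it also gives $|X'|\le(-2G')^{1/2}\le-CG^{-3/4}G'$, which integrates to the first.
\end{proof}

\begin{corollary}[Stability]\label{c:stability}
Let $\Gamma$ carry $a$. There is $\eps_1=\eps_1(\Gamma,a)>0$ with the following property. If at some time $G<\eps_1$ and every component of $\Gamma$ has hyperbolic length less than $\frac14$, then the solution converges and satisfies \eqref{rates}.
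\end{corollary}
\begin{proof}
As long as these lengths stay below $1$, the pair $(h,a)$ has a fixed gap of type (b). The path $X$ then has length at most $C\eps_1^{1/4}$. For small $\eps_1$, \eqref{wolpert} shows that the lengths stay below $\frac12$. So the gap persists for all time, $X$ has finite length, and it converges in the complete space $\Mb$. Corollary~\ref{c:length} gives $G=O(\tau^{-2})$, and bounds the length after time $\tau$ by $O(\tau^{-1/2})$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

\textbf{Step 1}: Part (iii) and the final assertions. Suppose $\diam\Omega<\delta$. Proposition~\ref{p:necessary} gives a multicurve $\Gamma$ that carries $a$, so $a$ is isotropic. This proves (iii). Since $G\to0$, the hypotheses of Corollary~\ref{c:stability} hold at all large times. Hence the solution converges and satisfies \eqref{rates}. The pinched multicurve carries $a$ by the last sentence of Proposition~\ref{p:necessary}.

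\textbf{Step 2}: Part (i). If $a$ is rational, then $(h(\tau),a)$ has a fixed gap of type (a) at all times. By Lemma~\ref{l:decay} and Corollary~\ref{c:length}, $X$ has finite length, so the solution converges.

\textbf{Step 3}: Openness. Given a convergent solution, choose $t_0$ so that the inequalities \eqref{t0} are strict. The same $t_0$ then serves for nearby data. By Step 1, the hypotheses of Corollary~\ref{c:stability} hold at some finite time. They are open conditions, so they also hold for nearby data in the same class.

\textbf{Step 4}: Convergent solutions in an isotropic class. Write $a$ as in \eqref{carried} and let $L=2+\max|\lambda_i|$. The $C^{1,1}$ function $f_0(r)=\cosh((|r|-L)_+)$ satisfies $f_0''\le f_0$. Let $f=f_0*\varphi$, where $\varphi\ge0$ is smooth, even, supported in $[-1,1]$, and normalized by $\int\varphi\cosh=1$. Then $f''\le f$. Moreover, $f$ is a constant at most $1$ for $|r|\le L-1$, and $f=\cosh(|r|-L)$ for $|r|\ge L+1$.

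Take a hyperbolic metric in which every $\gamma_i$ has small length $\ell$. Replace each collar $dr^2+\ell^2\cosh^2r\,d\theta^2$, $|r|\le2$, by
\[
dr^2+\ell^2f(r)^2d\theta^2,\qquad|r|\le L+2 .
\]
The result is a smooth metric $g$ on $M$ with $K\ge-1$ and $A-A_0=O(\ell)$. Represent $a$ by a form $\beta$ that equals $b_i(r)\,dr$ in the $i$-th collar and vanishes elsewhere, with $|b_i|\le1$ and $b_i$ supported in the flat part. This is possible by the choice of $L$. Then $S\ge0$ and $|\beta|\le1$, so \eqref{t0} holds with $t_0=\frac12$. By \eqref{GB}, $G\le4(A-A_0)=O(\ell)$. Since $h\le g$, each $\gamma_i$ has $h$-length at most $\ell$. For small $\ell$, Corollary~\ref{c:stability} applies.

\textbf{Step 5}: Non-convergent solutions in an irrational isotropic class. Let $\iota$ be given by Lemma~\ref{l:involution}. By averaging, choose $\iota$-invariant initial data in the class. By uniqueness the solution stays invariant, and hence so does $h(\tau)$. The simple closed geodesics of $h(\tau)$ shorter than a given $\eps<\frac14$ form an $\iota$-invariant multicurve, which cannot carry $a$. By Proposition~\ref{p:necessary}, $\diam\Omega\ge\delta$. This completes the proof of (ii).\qed

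\section{Proof of Theorem~\ref{t:fractions}}\label{s:fractions}

\subsection{The equation for the conformal structure}
For $X\in\mathcal T$, let $\beta_0$ be the harmonic representative of $a$ and $E_0(X)$ its energy. The tensor $(\beta_0\otimes\beta_0)^\circ$ is divergence-free, so the first variation of energy gives
\[
\nabla E_0=-(\beta_0\otimes\beta_0)^\circ,\qquad|\nabla E_0|^2=\tfrac12\int|\beta_0|_h^4\,dA_h .
\]
Over a compact set $\K\subset\M$, elliptic estimates for harmonic forms and holomorphic quadratic differentials yield
\begin{equation}\label{thick}
cE_0\le|\nabla E_0|\le CE_0,\qquad\|\Pi k\|_{L^2}\le C\|k\|_{L^1}.
\end{equation}
The Poincar\'e constant of $h$ is bounded there as well. The next proposition needs no symmetry. A related gradient flow arises as a limit of Teichm\"uller harmonic map flow in \cite{Hux}.

\begin{proposition}\label{p:effective}
For compact $\K\subset\M$ and $\eps>0$ there is $C$ such that
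\[
|X'+2\nabla E_0|\le\eps E_0+CD
\]
at all sufficiently large times at which $X$ lies over $\K$.
\end{proposition}
\begin{proof}
At such times $\sup w\to0$ by Lemma~\ref{l:conformal}. Write $\beta=\beta_0+d\varphi$. The Poincar\'e inequality gives $\|d\varphi\|_{L^2}^2\le C\|d^*\beta\|_{L^2}^2\le CD$. By \eqref{speed} and \eqref{thick},
\begin{align*}
|X'+2\nabla E_0|&\le C\|e^{-2w}\beta\otimes\beta-\beta_0\otimes\beta_0\|_{L^1(h)}\\
&\le C\big(E_0\sup w+\sqrt{E_0}\,\|d\varphi\|_{L^2}+\|d\varphi\|^2_{L^2}\big).
\end{align*}
Young's inequality finishes the proof.
\end{proof}

\subsection{Symmetric solutions}\label{s:symmetric}
For odd $p$, the dihedral group of order $2p$ is generated by a rotation and a reflection whose commutator has order $p$. It is therefore the deck group of a cover of the torus branched over one point. By the Riemann--Hurwitz formula this cover has genus $p$, which gives the examples mentioned in the introduction.

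We recall the standard properties of such covers; compare \cite{GJ}. The map $z\mapsto X_z$ embeds $\HH^2$ holomorphically as the fixed set of $F$ in $\mathcal T$. A finite-index subgroup of $\SL_2(\Z)$ acts on this set by mapping classes of $M$. A subset of $\HH^2$ is relatively compact modulo $\SL_2(\Z)$ if and only if its image in $\M$ is relatively compact.

Harmonic forms on a flat torus are parallel, so
\[
E_0(X_z)=|F|\,a_1^2\,\frac{|z-\xi|^2}{\operatorname{Im}z},
\]
where $a_1$ now denotes the corresponding period of $a$. In the coordinate
\[
\zeta=x+iy=\frac{-1}{|F|\,a_1^2\,(z-\xi)}\in\HH^2
\]
we have $E_0=1/y$, and the ray defining $\Lambda(\xi)$ becomes $\{x=0,\ y\to\infty\}$.

Since $E_0$ is $F$-invariant, $\nabla E_0$ is tangent to the fixed set. The Weil--Petersson metric is Hermitian, so on this complex curve it is conformal to the hyperbolic metric. The two are comparable over $\K$. By \eqref{thick}, it follows that $-2\nabla E_0=\kappa\,\partial_y$ with $c\le\kappa\le C$ over $\K$. Proposition~\ref{p:effective} thus gives $|\zeta'-i\kappa|\le\eps+CyD$ for any $\eps>0$. Renaming $\eps$, we obtain at all large times at which $X$ lies over $\K$
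\begin{equation}\label{ode}
c-CyD\le y'\le C+CyD,\qquad|x'|\le\eps y'+CyD,
\end{equation}
with $C=C(\K,\eps)$. Let $\eps\le\frac1{10}$. If \eqref{ode} holds on $[\tau',\tau]$ and $C\int_{\tau'}^\infty D\le\eps$, then integration gives
\begin{equation}\label{vertical}
\max_{[\tau',\tau]}y\le e^\eps y(\tau),\qquad|x(\tau)-x(\tau')|\le3\eps\,y(\tau).
\end{equation}
The condition on $D$ holds for large $\tau'$ by \eqref{monotone}. Also $E_0\le E$, so Lemma~\ref{l:decay} gives
\begin{equation}\label{ygrows}
y\ge\tau/A(0)\qquad\text{at all times.}
\end{equation}

\subsection{Excursions into the cusps}
We have no equation like \eqref{ode} deep in the cusps of $\mathcal C$. The next lemma shows that none is needed. For $q\in\Q\cup\{\infty\}$ and $L\ge2$, let $B_q(L)$ be the image of $\{\operatorname{Im}z\ge L\}$ under an element of $\SL_2(\Z)$ taking $\infty$ to $q$. For fixed $L$ these horoballs are disjoint and locally finite, and their complement lies over a compact subset of $\M$. Because $\xi$ is irrational, they are Euclidean discs in the $\zeta$-plane:
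\[
B_q(L)=\{(x-x_q)^2+y^2\le y\,d_q/L\},\qquad d_q>0.
\]

\begin{lemma}\label{l:shadow}
Fix $L_0\ge2$. Then $x/y\to0$ as $\tau\to\infty$ through times at which $\zeta$ is not in the interior of any $B_q(L_0)$.
\end{lemma}
\begin{proof}
Fix $L\ge8L_0$ and $\eps\le\frac1{10}$. After some time $\tau_1$, \eqref{vertical} holds on every interval on which $\zeta$ avoids the interiors of the $B_q(L)$. If $\zeta$ eventually avoids all of them, then $\limsup|x|/y\le3\eps$. Otherwise, list the horoballs $B_q(L)$ met after $\tau_1$ in order, omitting immediate repetitions. Write $q_k$, $x_k$ and $d_k$ for their data. The list is infinite by \eqref{ygrows}.

Consider a time $\tau$ such that $B_{q_k}(L)$ is the last horoball met strictly before $\tau$, and $\zeta(\tau)=x+iy$ is not in the interior of $B_{q_k}(L_0)$. Apply \eqref{vertical} from the last time spent in $B_{q_k}(L)$. It gives
\[
|x-x_k|\le\min\Big\{\sqrt{2yd_k/L},\ \frac{d_k}{2L}\Big\}+3\eps y .
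\]
Hence $yd_k/L_0\le(x-x_k)^2+y^2\le4yd_k/L+2y^2$, and therefore
\begin{equation}\label{exit}
d_k\le4L_0y,\qquad|x-x_k|\le(2L_0/L+3\eps)\,y .
\end{equation}

Now use \eqref{exit}, with $2$ in place of $L_0$, at the time when $\zeta$ reaches $B_{q_{k+1}}(L)$. At that time $y\le d_{k+1}/L$ and $|x-x_{k+1}|\le d_{k+1}/(2L)$. We get
\[
d_k\le\tfrac12d_{k+1},\qquad|x_{k+1}-x_k|\le2d_{k+1}/L .
\]
Summing gives $|x_k-x_1|\le4d_k/L$. Combined with \eqref{exit}, this shows that
\[
|x-x_1|\le(18L_0/L+3\eps)\,y
\]
at all large times considered in the statement. Since $y\to\infty$, and $L$ and $\eps$ are arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fractions}]
Suppose $X(\tau_j)$ converges in $\M$ with $\tau_j\to\infty$. Then $\zeta(\tau_j)$ avoids all $B_q(L_0)$ for some $L_0$. By Lemma~\ref{l:shadow}, its hyperbolic distance from $iy(\tau_j)$ tends to zero. Thus $\Omega\cap\M\subset\Lambda(\xi)$.

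Conversely, suppose the surfaces with parameters $\zeta=iy_j$, $y_j\to\infty$, converge in $\M$. Choose $L_0$ so that these points are at distance at least $1$ from all $B_q(L_0)$, and fix $0<\vartheta<1$. By Lemma~\ref{l:shadow}, at large times the path lies in the cone $\{|x|\le\vartheta y\}$ except during its excursions into these horoballs. Replace each excursion by the Euclidean segment joining its endpoints. By convexity, this segment lies in both the cone and the horoball. The new path stays in the cone and has $y\to\infty$, so it passes within distance $\vartheta$ of $iy_j$ for large $j$. It does so outside the horoballs, hence at a point of the original path. Thus $\Lambda(\xi)\subset\Omega$.

For the remaining claims we use classical facts about the ray ending at $\xi$ on a finite cover of the modular surface; see \cite{Ser}. The ray returns to a compact set at arbitrarily late times, since $\xi$ is irrational. It is bounded exactly when $\xi$ has bounded partial quotients, and it is asymptotic to a closed geodesic when $\xi$ is quadratic. By ergodicity of the geodesic flow, it is dense for almost every $\xi$.

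So $\Lambda(\xi)$ is nonempty, and it is compact exactly when the partial quotients are bounded. As $\Lambda(\xi)=\Omega\cap\M$ is open in the connected set $\Omega$, it is compact if and only if $\Omega\subset\M$. By Lemma~\ref{l:conformal}, this is equivalent to a bound on the normalized diameter. In that case \eqref{ode} holds at all large times and gives $y\le C\tau$. With \eqref{ygrows} and $x/y\to0$, the distance from the initial point is $\log\tau+O(1)$. This proves (i), and (ii) and (iii) follow from the facts just quoted.
\end{proof}

\section{Proof of Theorem~\ref{t:grf}}\label{s:grf}

\textbf{Step 1}: Reduction to $M$. In unnormalized variables, take
\[
\bar g=g+e^\psi(d\theta_1^2+d\theta_2^2),\qquad H=\alpha\wedge d\theta_1\wedge d\theta_2,\qquad\omega=e^{-\psi}\alpha,
\]
where $\psi$ is a function and $\alpha$ is a closed 1-form on $M$. The Ricci tensor of $\bar g$ equals $\ric_g-\nabla^2\psi-\frac12d\psi\otimes d\psi$ on the base and $-\frac12(\Delta\psi+|d\psi|^2)\bar g$ on the fiber. The tensor $H^2$ equals $2\omega\otimes\omega$ on the base and $2|\omega|^2\bar g$ on the fiber. The mixed terms vanish, and $d^*H=e^\psi(d^*\omega)\,d\theta_1\wedge d\theta_2$. After we subtract the Lie derivative along $\nabla\psi$, \eqref{grf} becomes
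\begin{gather*}
\partial_tg=-2\ric+d\psi\otimes d\psi+\omega\otimes\omega,\qquad\partial_t\psi=P_1,\qquad\partial_t\alpha=d(e^\psi P_2),\\
P_1=\Delta\psi+|\omega|^2,\qquad P_2=-d^*\omega-\langle d\psi,\omega\rangle .
\end{gather*}
Write $\alpha=du$ on $\tilde M$. This system is the Ricci--harmonic map flow with coupling constant $\frac12$ for the equivariant map $\phi=(\psi,u)$ into the hyperbolic plane $d\psi^2+e^{-2\psi}du^2$. Its tension field has orthonormal components $P_1,P_2$.

We use the evolution equations of \cite[Section 4]{Mul}. We also use the result of \cite[Section 6]{Mul} that bounds on the curvature and on $d\phi$ give interior-in-time bounds on all their derivatives, and allow the flow to be continued. These are maximum principle arguments for quantities that descend to $M$, so they apply to equivariant maps.

Normalize as in Section~\ref{s:estimates} with $t_0=\frac12$. Put
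\[
e(\phi)=\tfrac12(|d\psi|^2+|\omega|^2),\qquad S=2K+2-e(\phi),\qquad T=\tfrac12(d\psi\otimes d\psi+\omega\otimes\omega)^\circ .
\]
Then $\partial_\tau g=-Sg+2T$ and
\[
(\partial_\tau-\Delta)S=S(S-2)+2|T|^2+P_1^2+P_2^2 .
\]
So $S\ge0$ is preserved. With $E=\int e(\phi)\,dA$ and $D=\int(2|T|^2+P_1^2+P_2^2)\,dA$, the identities \eqref{GB} and \eqref{monotone} hold as before. We also have $X'=2\Pi(e^{-2w}T)$ and $|X'|^2\le2D$.

\textbf{Step 2}: Initial data. Let $h_0$ be the $F$-invariant hyperbolic metric of $X_{\xi+i}$. Let $\alpha_1$ be an invariant harmonic form whose ratio of periods is $\xi$. Start from $g=(1+s)h_0$, $\psi=0$ and $\alpha=s\alpha_1$. For small $s>0$ we have $S\ge0$, and $G(0)\to0$ as $s\to0$.

Define $E_0$ and $\zeta$ as in Section~\ref{s:fractions}, now for the class $[\alpha]$. Then $x(0)=0$. The closed $1$-neighborhood of the ray $\{iy:y\ge y(0)\}$ lies over a compact set $\K$ independent of $s$, because $\xi$ has bounded partial quotients. Let $[0,\tau_*)$ be the maximal interval on which the solution exists, $|K|<2$, and $\zeta$ is at distance less than $1$ from the ray.

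On this interval $e(\phi)\le2K+2\le6$. All derivatives of $K$ and $d\phi$ are thus bounded independently of $s$; for $\tau\le1$ we use continuous dependence on the data. Since $G\le G(0)$, Lemma~\ref{l:conformal} and interpolation show that $w$, $S$ and $e(\phi)$ are uniformly $o(1)$, and hence so is $\operatorname{osc}\psi$. Here $o(1)$ denotes a quantity that tends to zero with $G$.

\textbf{Step 3}: The solution follows the ray. Let $\bar\psi$ be the mean of $\psi$, put $\lambda=\frac12e^{-2\bar\psi}$, and write $\alpha=\alpha_0+d\varphi$ with $\alpha_0$ harmonic. We have
\[
\Delta\psi=P_1-|\omega|^2,\qquad d^*\alpha=-e^\psi\big(P_2+2\langle d\psi,\omega\rangle\big).
\]
In $L^2$ norms, the Poincar\'e inequality gives $\|d\psi\|^2+\lambda\|d\varphi\|^2\le CD+o(1)\|\omega\|^2$. Also $\|\omega\|^2\le C\lambda(E_0+\|d\varphi\|^2)$. Absorbing the small term, we find
\begin{equation}\label{grferror}
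\|d\psi\|^2+\lambda\|d\varphi\|^2\le CD+o(1)\lambda E_0,\qquad E\le C(\lambda E_0+D).
\end{equation}
As in Proposition~\ref{p:effective}, it follows that for each $\eps>0$
\begin{equation}\label{grfeffective}
|X'+2\lambda\nabla E_0|\le\eps\lambda E_0+C_\eps D
\end{equation}
once $G$ is small enough. In the coordinate $\zeta$, after renaming $\eps$,
\begin{equation}\label{grfode}
y'\ge c\lambda-CyD,\qquad|x'|\le\eps y'+CyD .
\end{equation}
Take $\eps=\frac1{10}$. Since $\int D\,d\tau\le G(0)$, for small $s$ the estimate \eqref{vertical} holds with $\tau'=0$. So $\zeta$ stays within distance $\frac12$ of the ray, while $K=-1+o(1)$. Hence $\tau_*=\infty$. Fix such an $s$.

\textbf{Step 4}: Conclusion. By \eqref{thick}, \eqref{grfeffective} and $|X'|^2\le2D$, we have $\lambda E_0\le C(\sqrt D+D)$. By \eqref{grferror}, $E$ satisfies the same bound. Since $D$ is integrable and $E$ is monotone, $E\to0$. Then $G\to0$ by \eqref{monotone}. Thus $w\to0$, and \eqref{grfode} holds for every $\eps$ at large times. Moreover,
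\begin{equation}\label{psibar}
\bar\psi'=\frac1A\int\big(|\omega|^2-(\psi-\bar\psi)S\big)\,dA\le C(E+Z).
\end{equation}

We claim that $y\to\infty$. By \eqref{grfode}, the function $y\exp(C\int_0^\tau D)$ has derivative at least $c\lambda$. If the claim fails, this function is bounded, and so $\lambda$ is integrable. Since $E_0=1/y$ is bounded, $E$ is then integrable by \eqref{grferror}, and $Z$ is integrable by \eqref{monotone}. By \eqref{psibar}, $\bar\psi$ is bounded above. So $\lambda$ has a positive lower bound, which contradicts its integrability.

Now \eqref{vertical} gives $x/y\to0$. Hence the normalized metrics on $M$ accumulate exactly on $\Lambda(\xi)$. By \eqref{psibar}, $\max\psi\le o(\tau)$, so the torus fibers of $\bar g(t)$ have diameter $o(\sqrt t)$. This proves the diameter bound and identifies the Gromov--Hausdorff limits. The set $\Lambda(\xi)$ contains a complete geodesic of $\mathcal C$, and hence a continuum of non-isometric surfaces. Finally, $|\mathrm{Rm}_{\bar g}|+|H|^2$ is bounded by a multiple of $|K|+|\nabla d\phi|+|d\phi|^2$. This quantity is bounded in the normalized variables, and is therefore $O(1/t)$ in the original ones.\qed

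\end{document}
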